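\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CH}{\mathbb{C}\mathrm{H}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\ric}{\mathrm{ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ddb}{i\partial\bar\partial}

\begin{document}
\title[Scalar curvature rigidity in higher rank]{Scalar curvature rigidity of K\"ahler manifolds asymptotic to Hermitian symmetric spaces of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a K\"ahler manifold which is asymptotic to an Einstein Hermitian symmetric space $X$ of non--compact type and complex dimension at least two, and whose scalar curvature is at least that of $X$, is isometric to $X$. The rank of $X$ is arbitrary, no topological assumption is made, and we determine the optimal rate of decay. In higher rank this rate is strictly smaller than the volume entropy. For slower decay we prove a positive mass theorem with a Penrose type term.
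\end{abstract}
\maketitle

\section{Introduction}
Scalar curvature rigidity of symmetric spaces of non--compact type goes back to M.~Min-Oo's theorem on the real hyperbolic space (cf.~\cite{MinO,AnDa}). For Hermitian symmetric spaces of complex dimension $m\geq 2$ the question belongs to the K\"ahler category. Indeed, these spaces have no static potentials, so their scalar curvature can be increased by compactly supported Riemannian deformations (cf.~\cite{Cor}, and \cite{DaKr} for deformations with fixed volume).

M.~Herzlich \cite{Her} proved rigidity of $\CH^m$, $m$ odd, among K\"ahler spin manifolds which approach it at an exponential rate larger than $2m+2$. H.~Boualem and M.~Herzlich \cite{BoHe} treated even $m$ under an integrality condition on the K\"ahler class, and M.~Listing \cite{List} allowed almost Hermitian metrics at the cost of correction terms in the curvature bound. D.~Maerten and V.~Minerbe \cite{MaMi} obtained a positive mass theorem for $\CH^m$. Products of real hyperbolic spaces are studied under additional assumptions in \cite{ListP}. The proofs for $\CH^m$ depend on its K\"ahlerian Killing spinors. To our knowledge the K\"ahler problem has remained open for every irreducible Hermitian symmetric space of rank at least two. We solve it here in all ranks.

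Let $(X=G/K,g_0,J_0)$ be a Hermitian symmetric space of non--compact type and complex dimension $m\geq 2$, with $G$ the identity component of the isometry group. We assume $\mathrm{Ric}(g_0)=-\lambda g_0$, so the scalar curvature is $\scal_0=-2m\lambda$. This is automatic if $X$ is irreducible, and in general it means that $g_0$ is a multiple of the Bergman metric. Let $r$ be the distance to $o=eK$.

\begin{defn}
A connected K\"ahler manifold $(M,g,J)$ is \emph{asymptotic to $X$ of order $\tau>0$} if $M$ is the union of a smooth compact domain and a closed end $E$, glued along their boundaries, and $E$ is identified by a diffeomorphism with a set $\{r\geq R_0\}\subset X$ such that
\[
|g-g_0|+|\nabla^0g|+|J-J_0|\in O(e^{-\tau r}).
\]
The norms and the connection $\nabla^0$ are those of $g_0$.
\end{defn}

Such a manifold is complete. The identification need not be holomorphic. Fix a maximal flat subspace $\mathfrak a\subset T_oX$ with closed positive Weyl chamber $\mathfrak a^+$. Let $\rho$ be half the sum of the positive restricted roots, counted with multiplicities, and set
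\begin{equation}\label{tauX}
\tau_X:=|\rho|+\min\{\rho(H)\ :\ H\in\mathfrak a^+,\ |H|=1\}.
\end{equation}

\begin{thm}\label{main}
\begin{enumerate}
\item[(i)] Let $(M,g,J)$ be a K\"ahler manifold which is asymptotic to $X$ of order $\tau>\tau_X$. If $\scal\geq\scal_0$, then $M$ is holomorphically isometric to $X$.
\item[(ii)] There is a K\"ahler metric on $(X,J_0)$ which is asymptotic to $X$ of order $\tau_X$ and satisfies $\scal>\scal_0$ everywhere.
\end{enumerate}
\end{thm}

The volume entropy of $X$ is $2|\rho|$. We have $|\rho|<\tau_X\leq 2|\rho|$, with equality only in rank one. If the minimum of the holomorphic sectional curvature is normalized to $-4$, then $\tau_X$ equals
\[
2m,\qquad 1+\sqrt m,\qquad \ell+\sqrt{\ell(\ell+1)(2\ell+1)/6}
\]
for $\CH^m$, the polydisc $(\CH^1)^m$ and the Siegel upper half space of genus $\ell$, respectively.

Below the critical order there is a positive mass theorem. Let $\omega=g(J.,.)$ be the K\"ahler form, $\ric$ the Ricci form, and
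\[
\sigma:=\ric+\lambda\omega .
\]
Since $E$ is homotopy equivalent to $S^{2m-1}$, there is a $1$--form $b$ on $E$ with $db=\sigma$, and it is unique up to an exact form. Thus the \emph{mass}
\[
\mathfrak m:=\lim_{R\to\infty}\frac{2}{(m-1)!}\int_{\{r=R\}}b\wedge\omega^{m-1}
\]
does not depend on $b$. Note that $b$ need not extend to a primitive of $\sigma$ on $M$.

\begin{thm}\label{mass}
Let $(M,g,J)$ be a K\"ahler manifold which is asymptotic to $X$ of order
\begin{equation}\label{order}
\tau>|\rho|\quad\text{if }m\geq 3,\qquad \tau>\tfrac32|\rho|\quad\text{if }m=2 .
\end{equation}
Then there is a proper holomorphic map $f:M\to X$ which is biholomorphic over the complement of a finite set. Let $D$ be the divisor of its Jacobian. If $\scal\geq\scal_0$, then $\mathfrak m$ exists in $[0,\infty]$ and
\begin{equation}\label{penrose}
\mathfrak m\geq\int_M(\scal-\scal_0)+4\pi\,\vol(D),
\end{equation}
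where the volume is counted with multiplicities. In this case $\mathfrak m=0$ if and only if $M$ is holomorphically isometric to $X$.
\end{thm}

Taking $b=0$ gives rigidity of the Einstein metric at the lower order (\ref{order}).

\begin{cor}
A K\"ahler manifold with $\mathrm{Ric}=-\lambda g$ which is asymptotic to $X$ of an order satisfying (\ref{order}) is holomorphically isometric to $X$.
\end{cor}

In the proofs, bounded holomorphic functions take the place of Killing spinors. They yield the map $f$ and then a subharmonic potential $w$ of $\sigma$. The form $\sigma$ corresponds to twisting the canonical bundle by a line bundle with curvature proportional to $\omega$. Such line bundles define the spin$^c$ structures of \cite{BoHe,List}; we need only the form, and hence no integrality condition. Reading off positivity of mass from a contraction and its canonical divisor is due to H.-J.~Hein and C.~LeBrun \cite{HeLe} in the asymptotically Euclidean case.

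In higher rank Theorem \ref{main} requires a further argument. For $\tau_X<\tau<2|\rho|$ the spheres grow faster than the error terms decay, so the direct estimate of the boundary integral fails. We integrate over holomorphic discs instead, and compare $w$ with the Green function along an edge of the Weyl chamber.

\section{Preliminaries}
We write $\Delta=\mathrm{div}\,\mathrm{grad}$ and $d^cu=-du\circ J$, so that $dd^c=2\ddb$. Objects with index $0$ refer to $(g_0,J_0)$. Balls $B(x,s)$ and distances are taken with respect to $g_0$. Positive constants $c,C$ may change from line to line. We use the following facts about $X$.

\begin{enumerate}
\item[(a)] $X$ is biholomorphic to a bounded convex circular domain in $\C^m$ with $o=0$. Each irreducible factor, of rank $\ell$ say, contains a totally geodesic complex submanifold through $o$ which is a product of $\ell$ isometric hyperbolic discs. For unit tangent vectors $e_1,\dots,e_\ell$ of these discs, $\{\sum t_je_j:t_1\geq\dots\geq t_\ell\geq0\}$ is a Weyl chamber of this factor (cf.~\cite{Wolf}).
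\item[(b)] The bottom of the spectrum of $-\Delta_0$ is $|\rho|^2>0$, and $e^{-\tau r}\in L^2$ for $\tau>|\rho|$. There are no non--zero $L^2$ harmonic forms of degree different from $m$ (cf.~\cite{Bor,Gro}).
\item[(c)] For $\kappa\geq0$ let $\Gamma_\kappa$ be the Green function of $\kappa-\Delta_0$ with pole $o$. It is $K$--invariant, and by \cite[Thm.~4.2.2]{AnJi} there are constants $c,C,N$ with
\begin{equation}\label{green}
c\,|H|^{-N}\leq \Gamma_\kappa(\exp_oH)\,e^{\rho(H)+\sqrt{|\rho|^2+\kappa}\,|H|}\leq C
\end{equation}
for all $H\in\mathfrak a^+$ with $|H|\geq1$.
\end{enumerate}
By Harnack's inequality and interior estimates, the values of $\Gamma_\kappa$ on a unit ball in $\{r\geq2\}$ are uniformly comparable, and $|(\nabla^0)^k\Gamma_\kappa|\leq C_k\Gamma_\kappa$ there.

\begin{lem}\label{disc}
There are a unit vector $H_0\in\mathfrak a^+$ realizing the minimum in (\ref{tauX}) and a complete totally geodesic complex curve $\Sigma\ni o$, isometric to a hyperbolic disc, with $T_o\Sigma\perp H_0$.
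\end{lem}
\begin{proof}
Every $H\in\mathfrak a^+$ is a combination $\sum c_kH_k$, $c_k\geq0$, of unit vectors on the edges of $\mathfrak a^+$, and $|H|\leq\sum c_k$. Hence the minimum is attained on an edge. So we can take for $H_0$ a multiple of $e_1+\dots+e_k$ in one irreducible factor.

If $X$ is reducible or $k<\ell$, one of the discs in (a) is orthogonal to $H_0$. If $X$ is irreducible and $k=\ell\geq2$, take the diagonal disc $z\mapsto(\zeta z,\zeta^2z,\dots,\zeta^\ell z)$ with $\zeta=e^{2\pi i/\ell}$. It is orthogonal to $H_0$ because $\sum\zeta^j=0$. In the remaining case $X=\CH^m$ with $m\geq2$, and any complex geodesic orthogonal to $H_0$ will do.
\end{proof}

From now on $M$ is asymptotic to $X$ of an order $\tau$ satisfying (\ref{order}). This includes all $\tau>\tau_X$. Indeed, if $m=2$, then up to scale $X$ is $\CH^2$ with $(|\rho|,\tau_X)=(2,4)$ or the bidisc with $(|\rho|,\tau_X)=(\sqrt2,1+\sqrt2)$.

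Let $\varepsilon$ be a smooth positive function on $M$ which equals $e^{-\tau r}$ on $E$. We write $\chi$ for a cut off function which is supported sufficiently far out in $E$ and equals $1$ near infinity. Since $\nabla J=0$, we also have $|\nabla^0J|\leq C\varepsilon$.

\begin{lem}\label{ricci}
For large $r$ there is a $1$--form $a$ with $|a|\leq C\varepsilon$ and
\[
\sigma=da+\lambda(\omega-\omega_0).
\]
\end{lem}
\begin{proof}
For large $r$, taking the $(m,0)$--part with respect to $J$ and normalizing gives a unitary isomorphism from the canonical bundle of $(g_0,J_0)$ to that of $(g,J)$. It depends smoothly and pointwise on $(g,J)$. Under this isomorphism the two Levi--Civita connections therefore differ by an imaginary $1$--form bounded by $C(|\nabla^0g|+|\nabla^0J|)$. Comparing curvatures gives $\ric-\ric_0=da$ with $|a|\leq C\varepsilon$, and $\ric_0=-\lambda\omega_0$.
\end{proof}

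We call a function or tensor $u$, defined for large $r$, \emph{small} if
\[
u^*(x):=\sup_{B(x,1)}|u|
\]
is square integrable near infinity. Since $|u(y)|^2\leq C\int_{B(y,1)}(u^*)^2$, small tensors tend to zero, and the radius $1$ can be replaced by any other. The function $\varepsilon$ is small.

In normal coordinates of $g_0$ the coefficients of $g$ are uniformly bounded in $C^1$. The interior $W^{2,p}$ estimates therefore give, for large $r(x)$,
\begin{equation}\label{elliptic}
(|u|+|du|)^*(x)+\|\nabla^0du\|_{L^2(B(x,1))}\leq C\Bigl(\|u\|_{L^2(B(x,2))}+\sup_{B(x,2)}|\Delta u|\Bigr),
\end{equation}
and the same holds for $\Delta_0$. In particular, if $u\in L^2$ and $\Delta u$ is small, then $u$ and $du$ are small and $\nabla^0du\in L^2$ near infinity.

By (b) and a cut off argument, $\int_Mu^2\leq C\int_M|du|^2+C\int_{M'}u^2$ for a fixed compact domain $M'$ and all $u\in C_c^\infty(M)$. Since $M$ has infinite volume, Rellich's theorem shows that $-\Delta$ has a spectral gap. So $(-\Delta)^{-1}=\int_0^\infty e^{t\Delta}dt$ is bounded on $L^2(M)$ and preserves positivity. The function
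\[
v:=(-\Delta)^{-1}\varepsilon
\]
is positive, superharmonic and small.

\begin{lem}\label{oneforms}
Every closed $(1,0)$--form $\alpha\in L^2(M)$ vanishes.
\end{lem}
\begin{proof}
Since $E$ is simply connected, $\alpha=dk$ on $E$ for a holomorphic function $k$. Regard $\chi k$ as a function on $X$. By (b) the space $dW^{1,2}(X)$ is closed in $L^2$, and the component of $d(\chi k)$ orthogonal to it is harmonic, hence zero. After subtracting a constant we may thus assume $k\in L^2(E)$. Then $k$ tends to zero by (\ref{elliptic}).

Let $A=\max_{\partial E}|k|$ and $\bar v=v/\min_{\partial E}v$. For every $j\geq1$ the function $|k|^{1/j}$ is subharmonic and tends to zero, so the maximum principle gives $|k|\leq A\bar v^{\,j}$ on $E$. Hence $k$ vanishes on the non--empty open set $\{\bar v<1\}\cap E$. Since $\alpha$ is holomorphic, it vanishes on $M$.
\end{proof}

\section{Holomorphic contraction and Ricci potential}
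We first transplant the bounded holomorphic functions of $X$ to $M$. The passage from harmonic to holomorphic functions is a variant of the usual argument for functions of finite energy (cf.~\cite{Li,Gro}). It is essential that the estimate is uniform on the unit ball of $H^\infty(X)$.

\begin{lem}\label{transplant}
There is a small function $\delta$ with the following property. For each $h\in H^\infty(X)$ there is a unique holomorphic function $Th$ on $M$ with $Th-h\to0$ at infinity, and for large $r$
\begin{equation}\label{uniform}
\bigl(|Th-h|+|d(Th-h)|\bigr)^*\leq\delta\,\|h\|_\infty .
\end{equation}
The map $T$ is a unital algebra homomorphism with $\|Th\|_\infty\leq\|h\|_\infty$.
\end{lem}
\begin{proof}
Let $\|h\|_\infty\leq1$. Cauchy's estimates at $o$ and homogeneity bound $dh$ and $\nabla^0dh$ by a constant independent of $h$. Since $\bar\partial_0h=0$ and $\Delta_0h=0$, we obtain
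\begin{equation}\label{error}
|\bar\partial(\chi h)|+|\Delta(\chi h)|\leq C\varepsilon .
\end{equation}
Let $u_h\in W^{1,2}(M)$ solve $\Delta u_h=\Delta(\chi h)$, and set $Th=\chi h-u_h$. Then $|u_h|\leq Cv$, and (\ref{elliptic}) gives (\ref{uniform}) with $\delta(x)=C\sup_{B(x,2)}(v+\varepsilon)$.

The form $\bar\partial Th$ is in $L^2$. It lies in the kernel of the Hodge Laplacian, because $Th$ is harmonic and $g$ is K\"ahler. By completeness it is closed, and Lemma \ref{oneforms} applied to its conjugate shows $\bar\partial Th=0$. The remaining claims follow from the maximum principle. For instance, $Th_1\,Th_2-T(h_1h_2)$ is holomorphic and tends to zero.
\end{proof}

\begin{prop}\label{contraction}
There is a proper holomorphic map $f:M\to X$ such that $\mathrm{dist}(f(x),x)$ and $f^*\omega_0-\omega$ are small. Its critical set $Z$ is compact, $S=f(Z)$ is finite, and $f:M-Z\to X-S$ is biholomorphic.
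\end{prop}
\begin{proof}
Realize $X\subset\C^m$ as in (a) and set $f=(Tz_1,\dots,Tz_m)$. If $l\neq0$ is a linear form, then $l\circ f=Tl$ is not constant, because $l$ has no limit at infinity. The strong maximum principle gives $\mathrm{Re}\,(l\circ f)<\sup_X\mathrm{Re}\,l$. As $X$ is open and convex, $f(M)\subset X$.

We claim that $Th=h\circ f$ for all $h\in H^\infty(X)$. This holds for polynomials. It therefore holds for $h_t(z)=h(tz)$, $0<t<1$, which is a uniform limit of polynomials on $X$. As $t\to1$, (\ref{error}) and dominated convergence give $u_{h_t}\to u_h$ in $L^2$, and the claim follows.

Given $x$ with $r(x)$ large, choose $\gamma\in G$ with $\gamma(x)=0$. The components of $\gamma$ are bounded independently of $x$, so (\ref{uniform}) yields
\begin{equation}\label{close}
\|\gamma\circ f\circ\gamma^{-1}-\mathrm{id}\|_{C^1(B(o,1))}\leq C\delta(x).
\end{equation}
This proves the two smallness assertions, and it shows that $f$ is proper and is an injective local diffeomorphism near infinity. So $f$ has degree one. Since $f$ is holomorphic, each regular value has exactly one preimage.

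The set $Z$ is a compact analytic set, so $f$ is constant on each of its finitely many components. It remains to show $f^{-1}(S)=Z$. Suppose $f(x)=f(z)$ with $x\notin Z$ and $z\in Z$. The map $f$ is open near $x$, and $M-f^{-1}(S)$ is dense. Hence some regular value has one preimage near $z$ and another near $x$, which is impossible.
\end{proof}

The closed positive current $f_*\omega$ equals $(f^{-1})^*\omega$ on $X-S$, and $f_*\omega-\omega_0$ is small.

\begin{lem}\label{potential}
We have $f_*\omega=\omega_0+\ddb\varphi$ for a small function $\varphi$ which is smooth on $X-S$ and is the sum of a plurisubharmonic and a smooth function on $X$.
\end{lem}
\begin{proof}
On the convex domain $X$ both $f_*\omega$ and $\omega_0$ have plurisubharmonic potentials. Let $\psi$ be their difference, and let $\psi_1$ be a smooth function on $X$ which equals $\psi$ outside a compact set. Then $\ddb\psi_1$ is small. Let $\psi_2\in L^2(X)$ solve $\Delta_0\psi_2=\Delta_0\psi_1$. By (\ref{elliptic}), $\psi_2$ and $d\psi_2$ are small and
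\[
\xi:=\ddb(\psi_1-\psi_2)\in L^2 .
\]
This form is closed and primitive of type $(1,1)$, hence harmonic. It suffices to show $\xi=0$, for then $\varphi=\psi-\psi_1+\psi_2$ has the required properties. If $m\geq3$, this follows from (b).

Let $m=2$. For large $r$ join the identity to $f^{-1}$ by the geodesic homotopy. By (\ref{close}) its differential is bounded and its velocity is small. The homotopy formula shows that $(f^{-1})^*\omega-\omega$ has a small primitive near infinity. Next, $\omega-\omega_0$ is exact on $E$. Cutting off a primitive gives a closed form $\theta\in O(e^{-\tau r})$ on $X$ which equals $\omega-\omega_0$ near infinity. Since $H^2_c(\R^4)=0$, we conclude that $\xi=\theta+d\eta$ with $\eta\in L^2$. By completeness and $*\xi=-\xi$,
\[
\|\xi\|_{L^2}^2=-\int_X\theta\wedge\xi .
\]

If $X=\CH^2$ has holomorphic sectional curvature $-4$, then $\tau>3$. By \cite[Lemma 4]{List}, which is attributed there to Herzlich, a closed $2$--form in $O(e^{-\tau r})$ with $\tau>3$ has a primitive in $O(e^{-\tau r})$. This primitive is in $L^2$, so the integral vanishes.

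If $X$ is the product of two discs of curvature $-4$, then $\tau>2$. By the K\"unneth formula the forms $dk_1(z_1)\wedge dk_2(z_2)$, with $k_1,k_2$ harmonic polynomials, span a dense subspace of the $L^2$ harmonic $2$--forms. Let $r_1,r_2$ be the distances to the origin in the factors. The volume density is at most $Ce^{2r_1+2r_2}$, and $|k_1dk_2|\leq Ce^{-2r_2}$. Thus $\theta\wedge k_1dk_2$ is integrable, and so is its differential. Stokes' theorem on the complete manifold $X$ gives $\int\theta\wedge dk_1\wedge dk_2=0$. Again $\xi=0$.
\end{proof}

We define the \emph{Ricci potential} on $M-Z$ by
\begin{equation}\label{defw}
w:=\log\frac{f^*\omega_0^m}{\omega^m}+\lambda\,\varphi\circ f .
\end{equation}

\begin{prop}\label{propw}
The function $w$ is small, locally integrable on $M$, and tends to $-\infty$ along $Z$. On $M-Z$ it satisfies
\begin{equation}\label{eqw}
dd^cw=2\sigma,\qquad\Delta w=\scal-\scal_0 ,
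\end{equation}
and on $M$ we have $dd^cw\geq2\sigma+4\pi[D]$ as currents. If $\scal\geq\scal_0$, then either $w<0$ on $M-Z$, or $f$ is a holomorphic isometry.
\end{prop}
\begin{proof}
Let $F$ be the first term in (\ref{defw}). It is small by Proposition \ref{contraction} and tends to $-\infty$ along $Z$. The Poincar\'e--Lelong formula gives
\[
\ddb F=2\pi[D]+\ric+\lambda f^*\omega_0 .
\]
By Lemma \ref{potential}, $\varphi\circ f$ is small, locally integrable and bounded above. Moreover, $f^*\omega_0+\ddb(\varphi\circ f)$ is a positive current. It equals $\omega$ outside the null set $Z$, so it is at least $\omega$ on $M$. This proves all claims except the last one.

If $\scal\geq\scal_0$, then $w$ is subharmonic on the connected set $M-Z$. By its behavior at $Z$ and at infinity, either $w<0$ or $w\equiv0$. In the second case $Z$ is empty, $f$ is biholomorphic, and (\ref{defw}) becomes
\[
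(\omega_0+\ddb\varphi)^m=e^{\lambda\varphi}\omega_0^m .
\]
Hence $\varphi$ has neither a positive maximum nor a negative minimum. Since $\varphi$ tends to zero, it vanishes, and $\omega=f^*\omega_0$.
\end{proof}

The next estimate replaces the usual integration over large spheres. Fix $R_1$ so large that $E_1=\{r\geq R_1\}$ is disjoint from $Z$ and Lemma \ref{ricci} holds on $E_1$.

\begin{lem}\label{jensen}
Let $\gamma\in G$ satisfy $\gamma\Sigma\subset E_1$. Denote by $A_s$ the mean value over the circle of radius $s$ around $\gamma o$ in $\gamma\Sigma$. Then for all $R>0$
\begin{equation}\label{discest}
|w(\gamma o)|\leq A_R|w|+C\int_0^RA_s\bigl(\varepsilon\,(1+|dw|)\bigr)\,ds ,
\end{equation}
with $C$ independent of $\gamma$ and $R$.
\end{lem}
\begin{proof}
Let $B_s\subset\gamma\Sigma$ be the disc of radius $s$, and $L(s)$ the length of its boundary. Since $\gamma\Sigma$ is a complex curve for $J_0$, the form $d_0^cw$ restricts on $\partial B_s$ to the normal derivative of $w$ times the length element. Stokes' theorem, (\ref{eqw}) and Lemma \ref{ricci} give
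\[
L(s)\frac{d}{ds}A_sw=\int_{\partial B_s}\bigl(d_0^cw-d^cw+2a\bigr)+2\lambda\int_{B_s}(\omega-\omega_0).
\]
The first integrand is bounded by $C\varepsilon(1+|dw|)$ and the second by $C\varepsilon$. Divide by $L(s)$ and integrate over $[0,R]$. The second term then contributes at most
\[
C\int_0^RA_s(\varepsilon)\,L(s)\int_s^\infty\frac{ds'}{L(s')}\,ds .
\]
If $\Sigma$ has curvature $-k^2$, then $L(s)=2\pi k^{-1}\sinh ks$. So $L(s)\int_s^\infty L^{-1}$ is bounded on $(0,\infty)$, and (\ref{discest}) follows.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}(i)]
By Proposition \ref{propw} it suffices to exclude $w<0$. So assume $w<0$. With $H_0$ from Lemma \ref{disc}, choose $\kappa>0$ and $0<\vartheta<1$ such that
\[
\tau_\kappa:=\rho(H_0)+\sqrt{|\rho|^2+\kappa}<\vartheta\tau .
\]
This is possible because $\tau>\tau_X$. After increasing $R_1$ we have $\Delta\Gamma_\kappa\geq(\kappa-C\varepsilon)\Gamma_\kappa\geq0$ on $E_1$. For sufficiently small $c>0$ the subharmonic function $w+c\Gamma_\kappa$ is negative on $\partial E_1$, and it tends to zero at infinity. Therefore
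\begin{equation}\label{lower}
|w|\geq c\,\Gamma_\kappa\qquad\text{on }E_1 .
\end{equation}
Caccioppoli's inequality for the non--negative subharmonic function $w+w^*(x)$ on $B(x,1)$ gives $\int_{B(x,1/2)}|dw|^2\leq Cw^*(x)^2$. Since $w$ is small, both $w$ and $dw$ are in $L^2(E_1)$.

We now move $\Sigma$ to infinity in the direction $H_0$. As we have only an integral bound for $dw$, we average over nearby discs. Let $p_t\in G$ be the transvections along the geodesic $\exp_o(tH_0)$. For $t\geq2$ the function $\mathrm{dist}(p_{-t}o,.)$ has gradient $H_0\perp T_o\Sigma$ at $o$, and its Hessian on $B(o,1)$ is bounded independently of $t$. So there is a compact neighborhood $U$ of the identity in $G$ with the following property: for all $\gamma\in U$ and $t\geq2$ we have $\gamma o\in B(o,1)$, and the component of this gradient tangent to $\gamma\Sigma$ at $\gamma o$ has length at most $1-\vartheta^2$.

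Let $y\in\Sigma$, $s=r(y)$ and $q=\mathrm{dist}(p_{-t}o,\gamma o)\geq t-1$. Since $\gamma\Sigma$ is totally geodesic, the law of cosines in non--positive curvature gives
\[
r(p_t\gamma y)^2\geq q^2+s^2-2(1-\vartheta^2)qs\geq\vartheta^2(q^2+s^2).
\]
Hence
\begin{equation}\label{far}
r(p_t\gamma y)\geq\vartheta\max\{t-1,s\},
\end{equation}
and for large $t$ all discs $p_t\gamma\Sigma$, $\gamma\in U$, lie in $E_1$.

The group $G$ is unimodular. So the map $\gamma\mapsto p_t\gamma y$ pushes the Haar measure forward to a multiple of the volume measure of $X$, and this multiple does not depend on $t$ or $y$. By the Cauchy--Schwarz inequality and (\ref{far}),
\[
\int_U|dw|(p_t\gamma y)\,d\gamma\leq C\|dw\|_{L^2(E_1)},\qquad
\int_U|w|(p_t\gamma y)\,d\gamma\leq C\|w\|_{L^2(E_1\cap\{r\geq\vartheta s\})}.
\]
Apply (\ref{discest}) to $p_t\gamma$, integrate over $\gamma\in U$ and let $R\to\infty$. The term containing $A_R|w|$ tends to zero, and (\ref{far}) gives
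\[
\int_U|w(p_t\gamma o)|\,d\gamma\leq C\int_0^\infty e^{-\vartheta\tau\max\{t-1,s\}}ds\leq C\,t\,e^{-\vartheta\tau t}.
\]
On the other hand, $p_t\gamma o$ lies within distance $1$ of $\exp_o(tH_0)$. By (\ref{lower}), Harnack's inequality and (\ref{green}), the left hand side is at least $c\,t^{-N}e^{-\tau_\kappa t}$. For large $t$ this contradicts $\tau_\kappa<\vartheta\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Fix a non--zero function $\eta\geq0$ in $C_c^\infty(X)$, and set $V_\kappa=(\kappa-\Delta_0)^{-1}\eta$ for $\kappa\geq0$. These functions are smooth and positive, and $V_\kappa\leq V_0$. By Harnack's inequality and interior estimates, $V_\kappa$ is comparable to $\Gamma_\kappa$ near infinity, and $|(\nabla^0)^kV_\kappa|\leq C_kV_\kappa$ on $X$. Choose $0<\kappa<\min\{2\lambda,3|\rho|^2\}$. Then (\ref{green}) gives
\[
V_0\leq Ce^{-\tau_Xr},\qquad V_0^2\leq CV_\kappa .
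\]
Put $u=V_\kappa-V_0$, so that $\Delta_0u=\kappa V_\kappa$. For $t>0$ close to zero, $\omega_t=\omega_0+t\,\ddb u$ is a K\"ahler form which is asymptotic to $X$ of order $\tau_X$. The linearization of the scalar curvature at $\omega_0$ is
\[
-\tfrac12(\Delta_0-2\lambda)\Delta_0u=\tfrac{\kappa}{2}\bigl((2\lambda-\kappa)V_\kappa+\eta\bigr).
\]
The remainder in Taylor's formula is bounded by $Ct^2\sum_{k=2}^4|(\nabla^0)^ku|^2\leq Ct^2V_0^2$, uniformly on $X$ by homogeneity. Therefore
\[
\scal(\omega_t)-\scal_0\geq\bigl(\tfrac12\kappa(2\lambda-\kappa)\,t-Ct^2\bigr)V_\kappa ,
\]
which is positive for $t>0$ close to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mass}]
The map $f$ is given by Proposition \ref{contraction}. By (\ref{eqw}) the form $2b-d^cw$ is closed on $E_1$, hence exact. For $R>R_1$ let $M_R$ be the compact domain bounded by $\{r=R\}$. Since $w$ is smooth near $\partial M_R$, Stokes' theorem for currents and Proposition \ref{propw} give
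\[
\begin{split}
\frac{2}{(m-1)!}\int_{\{r=R\}}b\wedge\omega^{m-1}&=\frac{1}{(m-1)!}\int_{M_R}dd^cw\wedge\omega^{m-1}\\
&\geq\int_{M_R}(\scal-\scal_0)+4\pi\,\vol(D).
\end{split}
\]
The left hand side is non--decreasing in $R$, because $\Delta w\geq0$ on $E_1$. So $\mathfrak m$ exists and satisfies (\ref{penrose}).

If $\mathfrak m=0$, then $Z$ is empty and $\scal=\scal_0$. Thus $w$ is harmonic on $M$ and tends to zero, which means $w\equiv0$. By Proposition \ref{propw}, $f$ is a holomorphic isometry. Conversely, if $M$ is isometric to $X$, then $\sigma=0$ and $\mathfrak m=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AnDa} L.~Andersson and M.~Dahl. Scalar curvature rigidity for asymptotically locally hyperbolic manifolds. \emph{Ann. Global Anal. Geom.}, 16:1--27, 1998.
\bibitem{AnJi} J.-P.~Anker and L.~Ji. Heat kernel and Green function estimates on noncompact symmetric spaces. \emph{Geom. Funct. Anal.}, 9:1035--1091, 1999.
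\bibitem{Bor} A.~Borel. The $L^2$--cohomology of negatively curved Riemannian symmetric spaces. \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.}, 10:95--105, 1985.
\bibitem{BoHe} H.~Boualem and M.~Herzlich. Rigidity at infinity for even-dimensional asymptotically complex hyperbolic spaces. \emph{Ann. Sc. Norm. Super. Pisa (5)}, 1(2), 2002.
\bibitem{Cor} J.~Corvino. Scalar curvature deformation and a gluing construction for the Einstein constraint equations. \emph{Comm. Math. Phys.}, 214:137--189, 2000.
\bibitem{DaKr} M.~Dahl and K.~Kr\"oncke. Local and global scalar curvature rigidity of Einstein manifolds. arXiv:2109.09556.
\bibitem{Gro} M.~Gromov. K\"ahler hyperbolicity and $L_2$--Hodge theory. \emph{J. Differential Geom.}, 33:263--292, 1991.
\bibitem{HeLe} H.-J.~Hein and C.~LeBrun. Mass in K\"ahler geometry. \emph{Comm. Math. Phys.}, 347, 2016.
\bibitem{Her} M.~Herzlich. Scalar curvature and rigidity of odd-dimensional complex hyperbolic spaces. \emph{Math. Ann.}, 312:641--657, 1998.
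\bibitem{Li} P.~Li. On the structure of complete K\"ahler manifolds with nonnegative curvature near infinity. \emph{Invent. Math.}, 99:579--600, 1990.
\bibitem{List} M.~Listing. Scalar curvature rigidity of almost Hermitian manifolds which are asymptotic to $\CH^{2n}$. arXiv:math/0408092.
\bibitem{ListP} M.~Listing. Scalar curvature rigidity of hyperbolic product manifolds. \emph{Math. Z.}, 247, 2004.
\bibitem{MaMi} D.~Maerten and V.~Minerbe. A mass for asymptotically complex hyperbolic manifolds. arXiv:0911.0306.
\bibitem{MinO} M.~Min-Oo. Scalar curvature rigidity of asymptotically hyperbolic spin manifolds. \emph{Math. Ann.}, 285:527--539, 1989.
\bibitem{Wolf} J.~A.~Wolf. Fine structure of Hermitian symmetric spaces. In \emph{Symmetric spaces}, pages 271--357. Dekker, New York, 1972.
\end{thebibliography}

\end{document}
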